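\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Sums of two squares, uniformly in the degree]{Sums of two squares in short intervals over finite fields, uniformly in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

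\begin{abstract}
Bank, Bary-Soroker and Fehm proved that the polynomials $A^2+TB^2$ have density $\frac1{4^n}\binom{2n}{n}+O_n(q^{-1/2})$ in every interval $\deg(f-f_0)\leq\epsilon n$, where $f_0\in\FF_q[T]$ is monic of degree $n$, $q$ is odd and $\frac2n\leq\epsilon<1$. This is an asymptotic formula only when $q$ is large in terms of $n$.

We remove the dependence on the degree. The asymptotic formula holds, uniformly in all parameters, as soon as $q^\epsilon\to\infty$. For $\epsilon\geq\frac4n$ its relative error is $O_\epsilon(q^{-1})$, which is best possible. Over a fixed field with $q^\epsilon$ larger than an absolute constant, we show that as $n\to\infty$ the density in every such interval is $K_q/\sqrt{\pi n}$ up to a relative error of at most $\exp(-q^{\epsilon/3})+o(1)$, where $K_q$ is the analogue of the Landau--Ramanujan constant.

The proof combines a sieve on the symmetric group with a bound for the multiplicities of its representations in the cohomology of a symmetric complete intersection.
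\end{abstract}

\maketitle

\section{Introduction}

Write $b(n)=1$ if the integer $n$ is a norm from $\mathbb{Z}[i]$, that is, a sum of two squares, and $b(n)=0$ otherwise. Landau \cite{Landau} showed that the mean of $b$ up to $x$ is asymptotic to $K/\sqrt{\log x}$, with $K\approx0.764$. It is conjectured that for each fixed $0<\epsilon<1$ also
\begin{equation}\label{eq:conj}
\mean{b(n)}_{|n-x|\leq x^\epsilon}\sim\frac{K}{\sqrt{\log x}},\qquad x\to\infty,
\end{equation}
where angle brackets denote averages. The Generalized Riemann Hypothesis gives this for $\epsilon>\frac12$, see \cite{Hooley}. Our subject is the polynomial version of \eqref{eq:conj}, with $\epsilon$ arbitrarily small.

\subsection{Sums of Two Squares in Function Fields}
Throughout, $q$ is a power of an odd prime $p$, the set of monic polynomials of degree $n$ in $\FF_q[T]$ is $\M_{n,q}$, and $\|f\|=q^{\deg f}$. For monic $f$, put $b_q(f)=1$ if $f=A^2+TB^2$ for some $A,B\in\FF_q[T]$, and $b_q(f)=0$ otherwise. Call a prime polynomial $P\neq T$ \emph{inert} if $P(-T^2)$ is irreducible, and \emph{split} otherwise. Bary-Soroker, Smilansky and Wolf \cite[Thm.~2.5]{BSW} showed that
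\begin{equation}\label{eq:fermat}
b_q(f)=1\iff\text{every inert prime divides $f$ to an even power.}
\end{equation}
Set
\[
a_n=\frac1{4^n}\binom{2n}{n}\sim\frac1{\sqrt{\pi n}},\qquad
K_q=(1-q^{-1})^{-1/2}\prod_{P\text{ inert}}(1-\|P\|^{-2})^{-1/2}.
\]
Refining \cite{BSW}, Gorodetsky \cite{G17} proved Landau's theorem in the uniform form
\[
B_{n,q}:=\mean{b_q(f)}_{f\in\M_{n,q}}=K_q\,a_n\left(1+O\Big(\frac1{qn}\Big)\right).
\]

\subsection{Earlier Work on Short Intervals}
For $f_0\in\M_{n,q}$ and $0\leq h\leq n$, let
\[
I(f_0,h)=\{f\in\FF_q[T]:\deg(f-f_0)<h\}.
\]
This set has $q^h$ elements, and for $h=\lfloor\epsilon n\rfloor+1$ it is the interval $\|f-f_0\|\leq\|f_0\|^\epsilon$. The main theorem of Bank, Bary-Soroker and Fehm \cite{BBF} is that
\begin{equation}\label{eq:BBF}
\mean{b_q(f)}_{\|f-f_0\|\leq\|f_0\|^\epsilon}=a_n+O_n(q^{-1/2}),\qquad \tfrac2n\leq\epsilon<1,
\end{equation}
and they showed that this can fail for $\epsilon<\frac2n$. The result was extended to correlations in \cite{BF} and to norms from other Galois extensions in \cite{BGKS}. Gorodetsky and Rodgers \cite{GR} computed the variance over $f_0$. In all these short interval results the degree is fixed while $q$ grows. For the related Chebotarev theorem in short intervals, \cite[\S1.2]{BGKS} poses the problem of letting $n$ tend to infinity before $q$ when $\epsilon\leq\frac12$.

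When $n$ is large compared to $q$, arguments based on the Riemann Hypothesis reach $\epsilon>\frac12$; see Gorodetsky \cite{G20} for a general theorem of this kind. Sawin \cite{Sawin} passed this barrier for the divisor functions $d_k$, with $k$ a positive integer and the field large in terms of $k$. He also treated the functions attached to arbitrary irreducible representations of $S_n$. There the error term carries a factor $3(n+2)^{2n-h}$, lowered to $(2n+2)^n$ by Wan and Zhang \cite{WZ}, so $q$ has to exceed a power of $n$. The function $b_q$ is akin to $d_{1/2}$, in which every irreducible representation of $S_n$ occurs.

\subsection{Short Intervals in Arbitrary Degree}
Our main result makes \eqref{eq:BBF} uniform in $n$, with an error that is measured relative to the main term.

\begin{theorem}\label{thm:main}
Let $q$ be odd, $n>2$, $\frac2n\leq\epsilon<1$ and $f_0\in\M_{n,q}$. Then
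\begin{equation}\label{eq:mainasymp}
\mean{b_q(f)}_{\|f-f_0\|\leq\|f_0\|^\epsilon}\sim\frac1{4^n}\binom{2n}{n},\qquad q^\epsilon\to\infty,
\end{equation}
uniformly in $n$, $\epsilon$ and $f_0$. If $\epsilon\geq\frac4n$, then
\begin{equation}\label{eq:mainerror}
\mean{b_q(f)}_{\|f-f_0\|\leq\|f_0\|^\epsilon}=\frac1{4^n}\binom{2n}{n}\left(1+O_\epsilon(q^{-1})\right),
\end{equation}
with an implied constant depending on $\epsilon$ alone. For $\frac2n\leq\epsilon<\frac4n$ the same holds with $q^{-1/2}$ in place of $q^{-1}$.
\end{theorem}

The error $q^{-1}$ cannot be improved for any $n$, see Section~\ref{sec:sharp}. Once the constant $K_q$ is included in the main term, the error in large degree becomes far smaller.

\begin{theorem}\label{thm:fixed}
There is an absolute constant $C_0$ with the following property. If $q$ is odd, $0<\epsilon<1$ and $q^\epsilon\geq C_0$, then
\[
\limsup_{n\to\infty}\ \max_{f_0\in\M_{n,q}}\left|\frac{\sqrt{\pi n}}{K_q}\mean{b_q(f)}_{\|f-f_0\|\leq\|f_0\|^\epsilon}-1\right|\leq\exp(-q^{\epsilon/3}).
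\]
\end{theorem}

In particular, over such a field every interval of length $\|f_0\|^\epsilon$ and large degree contains the conjectured order of magnitude of sums of two squares. The exact analogue of \eqref{eq:conj} for fixed $q$ says that this upper limit is zero. We do not prove that statement.

Both theorems come from one inequality. Given $n$ and $h$, put
\begin{equation}\label{eq:stheta}
s=\Big\lfloor\frac np\Big\rfloor-\Big\lfloor\frac{n-h}p\Big\rfloor\leq\Big\lceil\frac hp\Big\rceil,\qquad\theta=\frac{h-s-1}2.
\end{equation}

\begin{theorem}\label{thm:master}
There is an absolute constant $C$ such that for all odd $q$, all $1\leq h\leq n$, all $f_0\in\M_{n,q}$ and all integers $k\geq1$,
\[
\left|\frac{\mean{b_q(f)}_{f\in I(f_0,h)}}{B_{n,q}}-1\right|\leq(Ck)^nq^{-\theta}+Ck^{-k}.
\]
For $k\geq n$ the term $Ck^{-k}$ may be omitted.
\end{theorem}

The choice $k=n$ sharpens \eqref{eq:BBF} in fixed degree as well:
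\begin{equation}\label{eq:fixedn}
\mean{b_q(f)}_{f\in I(f_0,h)}=B_{n,q}+O_n(q^{-\theta}).
\end{equation}
This is the exponent that Sawin \cite{Sawin} obtained for the functions mentioned above. For $p>n$ it equals $\frac{h-1}2$, and Section~\ref{sec:sharp} gives intervals for which it is attained. By \eqref{eq:fixedn}, the formula \eqref{eq:BBF} also holds for $\frac1n\leq\epsilon<\frac2n$ whenever $p\nmid n(n-1)$.

\subsection{Methods}
Let $\omega(\sigma)$ be the number of cycles of $\sigma\in S_n$. Up to a correction for repeated factors, the sum of $b_q$ over an interval $I$ is an average over $S_n$, with weight $2^{-\omega(\sigma)}$, of twisted point counts of the variety
\[
Y=\Big\{(z_1,\dots,z_n):\prod_i(T+z_i^2)\in I\Big\}.
\]
We show this in Section~\ref{sec:twisted}. The use of such varieties goes back to Hast and Matei \cite{HM} and to Sawin \cite{Sawin}, and we follow Sawin's argument for the vanishing of their cohomology in high degrees.

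Uniformity in $n$ comes from two further ingredients. First, an irreducible representation $\rho$ of $S_n$ occurs in the cohomology of $Y$ at most $C^n\dim\rho$ times (Section~\ref{sec:betti}). The proof is an equivariant form of the specialization and slicing method of Wan and Zhang \cite{WZ}, which builds on Katz \cite{Katz}. For progressions to squarefree moduli, Betti number bounds for individual representations were obtained in a different way by Sawin \cite{SawinAP}. Our bound yields a Chebotarev theorem (Section~\ref{sec:cheb}) whose error is controlled by the Littlewood complexity of the class function, as in Bella\"iche's work \cite{Bellaiche} over number fields.

Second, we do not apply this theorem to $2^{-\omega}$ itself. We trap $2^{-\omega}$ between two class functions of complexity $(Ck)^n$ with nearly the same mean, and use the positivity of point counts. These functions come from transferring the Brun--Hooley sieve \cite{FH} to permutations (Section~\ref{sec:group}).

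Implied constants are absolute unless a subscript indicates otherwise, and so are $C_1$ and $C_2$.

\section{The symmetric group}\label{sec:group}

For a function $\phi$ on $S_n$ we write $\mean{\phi}$ or $\mean{\phi}_{S_n}$ for its mean. Given elements $w_1,w_2,\dots$ of a commutative $\mathbb{Q}$-algebra, let $w(\sigma)$ be the product of $w_j$ over the cycle lengths $j$ of $\sigma$, taken with multiplicity. The exponential formula reads
\begin{equation}\label{eq:exp}
\sum_{n\geq0}\mean{w}_{S_n}u^n=\exp\Big(\sum_{j\geq1}\frac{w_j}{j}u^j\Big).
\end{equation}
Thus $\mean{x^\omega}=\binom{x+n-1}{n}$, and in particular $\mean{2^{-\omega}}=a_n$.

\begin{lemma}\label{lem:mean}
If $n\geq1$ and $0\leq w_j\leq W$ for all $j\leq n$, then $\mean{w}_{S_n}\leq\frac Wn\exp\big(\sum_{j\leq n}w_j/j\big)$.
\end{lemma}

\begin{proof}
We may take $w_j=0$ for $j>n$. Differentiating \eqref{eq:exp} gives
\[
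n\mean{w}_{S_n}=\sum_{j=1}^nw_j\mean{w}_{S_{n-j}}\leq W\sum_{i\geq0}\mean{w}_{S_i},
\]
and the last sum is the value of \eqref{eq:exp} at $u=1$.
\end{proof}

\begin{definition}[cf.~\cite{Bellaiche}]
Let $\phi=\sum_\rho c_\rho\chi_\rho$ be the expansion of a class function on a finite group into irreducible characters. Its \emph{Littlewood complexity} is $\lambda(\phi)=\sum_\rho|c_\rho|\dim\rho$.
\end{definition}

This is a norm, and its value on the character of any representation is the dimension. Hence induction from a subgroup multiplies it by at most the index. It is also multiplicative on external products.

Let $\mu=(\mu_1,\dots,\mu_r)$ be a partition, possibly empty, of an integer at most $n$, and put $\mu_0=n-\mu_1-\dots-\mu_r$. For $\sigma\in S_n$, let $\kappa_\mu(\sigma)$ be the number of sets of cycles of $\sigma$ whose lengths form the partition $\mu$.

\begin{lemma}\label{lem:kappa}
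We have $\lambda(\kappa_\mu)\leq2^n\big(\sum_{l=0}^r\sqrt{\mu_l/n}\big)^{2n}$.
\end{lemma}

\begin{proof}
Let $V$ be the standard representation of $S_j$, of dimension $j-1$. The indicator function of the $j$-cycles in $S_j$ is
\[
\frac1j\det(1-\sigma\mid V)=\frac1j\sum_i(-1)^i\chi_{\wedge^iV}(\sigma),
\]
so its complexity is at most $2^j$. Take the external product of the function $1$ on $S_{\mu_0}$ with these indicator functions on $S_{\mu_1},\dots,S_{\mu_r}$, and induce it to $S_n$. The result counts ordered tuples of distinct cycles of lengths $\mu_1,\dots,\mu_r$, so it is a positive integer multiple of $\kappa_\mu$. With $x_l=\mu_l/n$, and omitting $l=0$ if $\mu_0=0$, we get
\[
2^{-n}\lambda(\kappa_\mu)\leq\frac{n!}{\mu_0!\cdots\mu_r!}\leq\prod_lx_l^{-\mu_l}=\Big(\prod_l(x_l^{-1/2})^{x_l}\Big)^{2n}\leq\Big(\sum_l\sqrt{x_l}\Big)^{2n},
\]
by the multinomial theorem and the weighted inequality of arithmetic and geometric means.
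\end{proof}

\begin{proposition}\label{prop:sieve}
For all integers $n,k\geq1$ there are real class functions $\phi^-\leq2^{-\omega}\leq\phi^+$ on $S_n$ with
\[
\lambda(\phi^\pm)\leq(C_1k)^n\qquad\text{and}\qquad\mean{\phi^+-\phi^-}\ll k^{-k}a_n.
\]
If $k\geq n$, then $\phi^+=\phi^-$.
\end{proposition}

\begin{proof}
For $0\leq i\leq\log_2n$, let $J_i$ be the set of integers in $(2^{-i-1}n,2^{-i}n]$. These sets partition $\{1,\dots,n\}$. If $j_0$ is the least element of $J_i$, then $J_i\subseteq[j_0,2j_0-1]$, so
\begin{equation}\label{eq:block}
\sum_{j\in J_i}\frac1j\leq1.
\end{equation}
Let $\omega_i(\sigma)$ be the number of cycles of $\sigma$ with length in $J_i$. Put $k_i=2k+2i$ and
\[
U_i=\sum_{r=0}^{k_i}\binom{\omega_i}{r}\Big(-\frac12\Big)^r,\qquad V_i=\binom{\omega_i}{k_i+1}2^{-k_i-1}.
\]
Since $k_i$ is even, Taylor's theorem for $(1-x)^{\omega_i}$, evaluated at $x=\frac12$, gives
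\begin{equation}\label{eq:taylor}
2^{-\omega_i}\leq U_i\leq2^{-\omega_i}+V_i.
\end{equation}
Define
\[
\phi^+=\prod_iU_i,\qquad\phi^-=\prod_iU_i-\sum_iV_i\prod_{l\neq i}U_l.
\]
Replacing the factors $U_i$ by $2^{-\omega_i}$ one at a time, we see from \eqref{eq:taylor} that
\[
0\leq\phi^+-2^{-\omega}\leq\sum_iV_i\prod_{l\neq i}U_l.
\]
Hence $\phi^-\leq2^{-\omega}\leq\phi^+$. If $k\geq n$, then all $V_i$ vanish and $\phi^+=\phi^-$.

\medskip\noindent
\emph{Claim 1: $\lambda(\phi^\pm)\leq(C_1k)^n$.}

The product $\prod_i\binom{\omega_i}{r_i}$ is the sum of the $\kappa_\mu$ over those $\mu$ that have exactly $r_i$ parts in $J_i$ for each $i$. So $\phi^\pm$ is a linear combination of functions $\kappa_\mu$, with coefficients of absolute value at most $1$, and each $\mu$ that occurs has at most $k_i+1$ parts in $J_i$. It also has at most $2^{i+1}$ parts in $J_i$, since its parts sum to at most $n$. Therefore
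\[
\sum_{l\geq0}\sqrt{\mu_l/n}\leq1+\sum_{i\geq0}\big(\min(2k,2^{i+1})+2i+1\big)2^{-i/2}\ll\sqrt k.
\]
There are at most $2^n$ partitions of integers not exceeding $n$, so the claim follows from Lemma~\ref{lem:kappa}.

\medskip\noindent
\emph{Claim 2: $\mean{\phi^+-\phi^-}\ll k^{-k}a_n$.}

By the binomial theorem, $V_i\leq\delta_i(1+k)^{\omega_i}$ with $\delta_i=(2k)^{-k_i-1}$. Letting $A$ run over the nonempty sets of indices, we obtain from \eqref{eq:taylor} that
\[
\phi^+-\phi^-\leq\sum_iV_i\prod_{l\neq i}(2^{-\omega_l}+V_l)\leq\sum_A\#A\cdot\prod_{i\in A}\delta_i(1+k)^{\omega_i}\prod_{i\notin A}2^{-\omega_i}.
\]
Lemma~\ref{lem:mean} and \eqref{eq:block} give
\[
\Big\langle\prod_{i\in A}(1+k)^{\omega_i}\prod_{i\notin A}2^{-\omega_i}\Big\rangle\leq\frac{k+1}n\exp\Big(\frac{1+\log n}2+(k+1)\#A\Big).
\]
Using $\#A\leq2^{\#A}$ and summing over $A$, we find
\[
\mean{\phi^+-\phi^-}\ll\frac k{\sqrt n}\big(\exp(\Delta)-1\big),\qquad\Delta=2\exp(k+1)\sum_{i\geq0}\delta_i.
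\]
As $\exp(k)\leq4^k$, we have $\Delta\ll k^{-2k-1}$. Since $a_n\gg n^{-1/2}$, the claim follows.
\end{proof}

\section{Connection with twisted point counts}\label{sec:twisted}

We factor the generating series of $b_q$ as in Landau's proof; compare \cite{G17,GR}. Define multiplicative functions $\beta$ and $\gamma$ on monic polynomials by the following local series. The column for $b_q$ is \eqref{eq:fermat}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
P&\sum_rb_q(P^r)x^r&\sum_r\beta(P^r)x^r&\sum_r\gamma(P^r)x^r\\\hline
\text{split}&(1-x)^{-1}&(1-x)^{-1}&1\\
\text{inert}&(1-x^2)^{-1}&(1-x^2)^{-1/2}&(1-x^2)^{-1/2}\\
T&(1-x)^{-1}&(1-x)^{-1/2}&(1-x)^{-1/2}
\end{array}
\]
Then $b_q$ is the Dirichlet convolution $\beta*\gamma$, and $0\leq\beta,\gamma\leq1$. The function $\gamma$ is supported on polynomials of the form $g^2$ or $Tg^2$, so
\begin{equation}\label{eq:Gamma}
\Gamma_d:=\sum_{D\in\M_{d,q}}\gamma(D)\leq q^{\lfloor d/2\rfloor}.
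\end{equation}

For $z\in\Fbar^n$ and $\sigma\in S_n$ put
\[
f_z=\prod_{i=1}^n(T+z_i^2),\qquad Z_\sigma=\{z\in\Fbar^n:z_i^q=z_{\sigma(i)}\text{ for all }i\}.
\]
A point of $Z_\sigma$ amounts to one element of $\FF_{q^j}$ for each cycle of length $j$. So $\#Z_\sigma=q^n$, and $f_z\in\M_{n,q}$ for $z\in Z_\sigma$.

\begin{proposition}\label{prop:beta}
For every $f\in\M_{n,q}$,
\[
\beta(f)=\frac1{n!}\sum_{\sigma\in S_n}2^{-\omega(\sigma)}\,\#\{z\in Z_\sigma:f_z=f\}.
\]
\end{proposition}

\begin{proof}
Call the right hand side $\beta'(f)$. We work in the monoid algebra of the monic polynomials, with basis $[f]$, completed with respect to the degree. By \eqref{eq:exp},
\[
\sum_f\beta'(f)[f]=\exp\bigg(\sum_{j\geq1}\frac1{2j}\sum_{z\in\FF_{q^j}}\Big[\prod_{i=0}^{j-1}(T+z^{2q^i})\Big]\bigg).
\]
If $-z^2$ has minimal polynomial $P$ of degree $d$, then $j=dr$ for some $r$ and the inner product is $P^r$. The number of $z\in\FF_{q^{dr}}$ with $P(-z^2)=0$ is $1$ for $P=T$ and $2d$ for split $P$. For inert $P$ it is $2d$ if $r$ is even and $0$ if $r$ is odd. With $x=[P]$, the contribution of $P$ to the exponent is therefore $-\frac12\log(1-x)$, $-\log(1-x)$ or $-\frac12\log(1-x^2)$ in the three cases. These are the logarithms of the local series of $\beta$.
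\end{proof}

In particular, $\beta$ has mean $a_n$ on $\M_{n,q}$, and so
\begin{equation}\label{eq:B}
B_{n,q}=\sum_{d=0}^n\Gamma_dq^{-d}a_{n-d}.
\end{equation}
This gives the facts about the full average that we need; see \cite{G17} for more precise ones.

\begin{lemma}\label{lem:B}
For $n\geq1$ we have $1+\frac1{2q}\leq B_{n,q}/a_n\leq1+O(q^{-1})$. For fixed $q$ we have $B_{n,q}/a_n\to K_q$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The ratio $a_{j-1}/a_j=\frac{2j}{2j-1}$ decreases to $1$ and is at most $\frac{j+1}j$. Hence $1\leq a_{n-d}/a_n\leq d+1$. The two bounds now follow from \eqref{eq:Gamma}, \eqref{eq:B}, $\Gamma_0=1$ and $\Gamma_1=\frac12$. By dominated convergence the limit is $\sum_d\Gamma_dq^{-d}$, whose Euler product is $K_q$.
\end{proof}

\section{Symmetric complete intersections}\label{sec:betti}

In this section varieties are over $\Fbar$. Sheaves are constructible $\Ql$-sheaves for a prime $\ell\neq p$, and we identify $\Ql$ with $\mathbb{C}$. Fix a nontrivial additive character of $\FF_p$, and let $\cL(\Phi)$ be the corresponding Artin--Schreier sheaf of a polynomial $\Phi$. We use three standard facts.
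\begin{enumerate}
\item[(A)] For a lisse sheaf $\cL$ on $\A^N$ we have $H^i_c(\A^N,\cL)=0$ for $i<N$. This is Artin's vanishing theorem together with Poincar\'e duality.
\item[(B)] Let $\Phi$ be a polynomial in $N$ variables, of degree $d$ prime to $p$, whose leading form defines a smooth projective hypersurface. Then $H^i_c(\A^N,\cL(\Phi))$ vanishes for $i\neq N$ and has dimension $(d-1)^N$ for $i=N$. In a family of such polynomials these groups form a lisse sheaf \cite[3.7.2--3.7.3]{Deligne}.
\item[(C)] The Fourier transform on $\A^N$ is exact for the perverse $t$-structure \cite[1.3.2.3]{Laumon}.
\end{enumerate}
A section of a sheaf on $\A^1$ is \emph{punctual} if it has finite support. If a sheaf has no nonzero punctual sections, then the dimension of each stalk is at most the generic rank.

The next lemma is a form of Deligne's weak Lefschetz theorem (cf.~\cite{WZ}). We include a proof for the reader's convenience.

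\begin{lemma}\label{lem:lefschetz}
Let $\cF$ be a sheaf on $\A^n$ whose support has dimension at most $e$. There is a nonzero linear form $\xi$ such that, for all but finitely many $v\in\Fbar$ and all $i>e$,
\[
\dim H^i_c(\A^n,\cF)\leq\dim H^{i-2}_c(\xi^{-1}(v),\cF).
\]
\end{lemma}

\begin{proof}
The complex $\cF[e]$ lies in perverse degrees $\leq0$, and by (C) so does its Fourier transform. Hence $H^i_c(\A^n,\cF\otimes\cL(\xi))=0$ for all $i>e$ and all $\xi$ in a dense open set of linear forms. Fix $\xi\neq0$ in this set, and put $\cG^j=R^j\xi_!\cF$.

For all but finitely many $t$, the form $t\xi$ lies in the same open set. Also $H^2_c(\A^1,\cG^j\otimes\cL(tx))=0$ for all $j$ and all but finitely many $t$, because the generic fibre of $\cG^j$ has only finitely many isomorphism classes of rank one quotients. For the remaining $t$ the Leray spectral sequence of $\cF\otimes\cL(t\xi)$ degenerates. So, for all but finitely many $t$,
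\[
H^0_c(\A^1,\cG^i\otimes\cL(tx))=H^1_c(\A^1,\cG^{i-1}\otimes\cL(tx))=0\qquad(i>e).
\]

Both groups then vanish for $t=0$ as well. The first consists of the punctual sections, so its dimension does not depend on $t$. The second is unchanged if $\cG^{i-1}$ is replaced by its quotient $\cG$ by the punctual sections. Now $\cG[1]$ is perverse, and by (C) so is its Fourier transform. The cohomology sheaf of this transform in degree $-1$ thus has no nonzero punctual sections. Its stalks are the groups $H^1_c(\A^1,\cG\otimes\cL(tx))$, and its generic rank is zero, so it vanishes.

By the Leray spectral sequence of $\cF$, the group $H^i_c(\A^n,\cF)$ is therefore a quotient of $H^2_c(\A^1,\cG^{i-2})$ for $i>e$. The dimension of the latter is at most the generic rank of $\cG^{i-2}$, which is the asserted bound.
\end{proof}

Representations of $S_n$ are self-dual, so the multiplicity of an irreducible $\rho$ in a representation $V$ is $\dim(V\otimes\rho)^{S_n}$.

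\begin{proposition}\label{prop:betti}
Let $X\subseteq\A^n$ be the common zero set of $r$ symmetric polynomials $F_1,\dots,F_r$ of degree at most $2n$, and assume that $\dim X\leq n-r$. Then, for each $i$, every irreducible representation $\rho$ of $S_n$ occurs in $H^i_c(X,\Ql)$ with multiplicity at most $\binom{5n}{n}\dim\rho$.
\end{proposition}

\begin{proof}
Choose $d\in\{4n+1,4n+2\}$ prime to $p$. Let $S_n$ act on $\A^{n+r}$ by permuting the coordinates $z_1,\dots,z_n$ and fixing the coordinates $y_1,\dots,y_r$. For $t\in\A^1$ consider the invariant polynomial
\[
\Phi_t=\sum_{j=1}^ry_jF_j(z)+t\Big(\sum_{j=1}^ry_j^2+\sum_{l=1}^nz_l^d\Big).
\]
The compactly supported direct image of $\cL(\Phi_0)$ under $(z,y)\mapsto z$ is the constant sheaf on $X$, placed in degree $2r$. Hence, as representations of $S_n$,
\begin{equation}\label{eq:XPhi}
H^i_c(X,\Ql)\cong H^{i+2r}_c(\A^{n+r},\cL(\Phi_0)).
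\end{equation}
By (A), this group vanishes for $i<n-r$.

\medskip\noindent
\emph{Claim 1: For $t\neq0$, the multiplicity of $\rho$ in $H^{n+r}_c(\A^{n+r},\cL(\Phi_t))$ is at most $\binom{5n}n\dim\rho$.}

In the invariant coordinates $y_j'=y_j+F_j/(2t)$ we have
\[
\Phi_t=t\sum_j(y_j')^2+\Psi_{1/(4t)},\qquad\text{where}\quad\Psi_v=t\sum_lz_l^d-v\sum_jF_j^2.
\]
By (B) and the K\"unneth formula, the representation in question is $H^n_c(\A^n,\cL(\Psi_{1/(4t)}))$. Since $\deg F_j^2<d$, fact (B) applies to the whole family $\Psi_v$, $v\in\A^1$. The isotypic components of the resulting lisse sheaf are direct summands, hence lisse, so the multiplicity of $\rho$ does not depend on $v$.

For $v=0$, the K\"unneth formula identifies the representation with the $n$-th tensor power of a space of dimension $d-1$, with the permutation action twisted by the sign. The trace of $\sigma$ on it is $\pm(d-1)^{\omega(\sigma)}$. So the multiplicity of $\rho$ is at most
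\[
\mean{(d-1)^\omega}\dim\rho=\binom{d+n-2}{n}\dim\rho\leq\binom{5n}n\dim\rho.
\]

\medskip\noindent
\emph{Claim 2: The proposition holds for $i=n-r$.}

Let $\cL$ be the Artin--Schreier sheaf of $\Phi_t$, viewed as a polynomial on $\A^{n+r+1}$, let $\pi$ be the projection to the $t$-line, and let $\cH=R^{n+r}\pi_!\cL$. By (A), $R^j\pi_!\cL=0$ for $j<n+r$. The Leray spectral sequence and (A) now give
\[
H^0_c(\A^1,\cH)=H^{n+r}_c(\A^{n+r+1},\cL)=0.
\]
So neither $\cH$ nor $(\cH\otimes\rho)^{S_n}$ has a nonzero punctual section. The dimension of the stalk of $(\cH\otimes\rho)^{S_n}$ at $t=0$ is thus at most its generic rank, and Claim~2 follows from Claim~1 and \eqref{eq:XPhi}.

\medskip\noindent
\emph{The remaining degrees.}

We use induction on $i-(n-r)$, for all $r$ and $X$ at once. Let $i>n-r$. Let $\varpi\colon X\to\A^n$ be the finite map given by the elementary symmetric polynomials, and apply Lemma~\ref{lem:lefschetz} to $\cF=(\varpi_*\Ql\otimes\rho)^{S_n}$ with $e=n-r$. For all but finitely many $v$, the multiplicity of $\rho$ in $H^i_c(X,\Ql)$ is at most its multiplicity in $H^{i-2}_c(X',\Ql)$, where
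\[
X'=\{z\in X:\xi(\varpi(z))=v\}.
\]
Choose such a $v$ for which $X'$ contains no irreducible component of $X$. Then $X'$ is defined by $r+1$ symmetric polynomials of degree at most $2n$, and it is empty or of dimension at most $n-r-1$. Since $(i-2)-(n-r-1)=i-(n-r)-1$, the induction hypothesis applies.
\end{proof}

\section{A Chebotarev theorem for short intervals}\label{sec:cheb}

Let $f_0=T^n+c_1T^{n-1}+\dots+c_n\in\M_{n,q}$ and $0\leq h<n$. Put $I=I(f_0,h)$ and $m=n-h\geq1$, and let $s$ be as in \eqref{eq:stheta}. With $e_j$ the $j$-th elementary symmetric polynomial, define $\overline Y\subseteq\mathbb{P}^n$ by
\begin{equation}\label{eq:Y}
e_j(z_1^2,\dots,z_n^2)=c_jz_0^{2j},\qquad1\leq j\leq m.
\end{equation}
Let $Y_\infty$ be its section by $z_0=0$. The affine part $Y=\overline Y\smallsetminus Y_\infty\subseteq\A^n$ is given by $\deg(f_z-f_0)<h$.

The map $z\mapsto f_z$ is finite and surjective. So for each fixed value of $z_0$, the solutions of \eqref{eq:Y} in $\A^n$ form a variety of dimension $h$. Hence $Y$ and $\overline Y$ are complete intersections of dimension $h$.

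Let $R\subseteq\overline Y$ be the closed set where the Jacobian matrix of \eqref{eq:Y} with respect to $z_1,\dots,z_n$ has rank less than $m$. Outside $R$, the variety $\overline Y$ is smooth and $Y_\infty$ is a smooth divisor. The following argument is adapted from \cite[Lemmas~2.2 and~2.3]{Sawin}.

\begin{lemma}\label{lem:sing}
We have $\dim R\leq s$.
\end{lemma}

\begin{proof}
Put $E(u)=\prod_{i=1}^n(1+uz_i^2)$. The $i$-th column of the Jacobian matrix lists the coefficients of $2z_iuE(u)/(1+uz_i^2)$ modulo $u^{m+1}$. Since $2E(u)$ is a unit modulo $u^{m+1}$, the rank equals that of the matrix $(z_i^{2j+1})$ with $1\leq i\leq n$ and $0\leq j<m$. By Vandermonde's determinant, this rank is $\min(m,\nu)$, where $\nu$ is the number of distinct nonzero values among $z_1^2,\dots,z_n^2$.

Let $z$ lie in the affine cone over $R\cap Y_\infty$. Then $\nu<m$ and $E\equiv1\bmod u^{m+1}$. The rational function
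\[
\frac{E'(u)}{E(u)}=\sum_{i=1}^n\frac{z_i^2}{1+uz_i^2}
\]
vanishes to order at least $m$ at $u=0$, while its numerator has degree less than $\nu$. So $E'=0$. Thus $E-1$ is a linear combination of the $s$ monomials $u^j$ with $m<j\leq n$ and $p\mid j$. As $z\mapsto E$ is finite, the cone has dimension at most $s$. Hence the hyperplane section $R\cap Y_\infty$ of $R$ has dimension at most $s-1$, and is empty if $s=0$. The lemma follows.
\end{proof}

For $\sigma\in S_n$ and a class function $\phi$ on $S_n$, put
\[
N_I(\sigma)=\#\{z\in Z_\sigma:f_z\in I\},\qquad\Sigma_I(\phi)=\frac1{n!}\sum_{\sigma\in S_n}\phi(\sigma)N_I(\sigma).
\]

\begin{theorem}\label{thm:cheb}
For every class function $\phi$ on $S_n$,
\[
\big|\Sigma_I(\phi)-\mean{\phi}q^h\big|\leq2^{7n}\lambda(\phi)\,q^{(h+s+1)/2}.
\]
\end{theorem}

\begin{proof}
By linearity we may assume that $\phi$ is the character of an irreducible representation $\rho$. The number $N_I(\sigma)$ counts the $\FF_q$-points of the twist of $Y$ by $\sigma$. So the Grothendieck--Lefschetz trace formula gives
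\[
\Sigma_I(\phi)=\sum_{i=0}^{2h}(-1)^i\operatorname{tr}\big(\mathrm{Frob}_q\mid(H^i_c(Y_{\Fbar},\Ql)\otimes\rho)^{S_n}\big).
\]
The eigenvalues of Frobenius in degree $i$ have absolute value at most $q^{i/2}$ by \cite[3.3.4]{Deligne}. The variety $Y$ satisfies the hypotheses of Proposition~\ref{prop:betti} with $r=m$, so the terms with $i\leq h+s+1$ contribute at most
\[
(2n+1)\,2^{5n}\dim\rho\cdot q^{(h+s+1)/2}.
\]
If $h\leq s+1$, there are no other terms and $q^h\leq q^{(h+s+1)/2}$. The theorem then follows from $2n+2\leq4^n$.

Suppose that $h>s+1$. We apply \cite[Lemma~2.4]{Sawin}, which says the following. Let $Y$ be the complement of a hyperplane section in a projective complete intersection of dimension $h$. Suppose that the complete intersection is smooth, and the section is a smooth divisor, outside a closed set of dimension at most $s<h-1$. Then $H^i_c(Y_{\Fbar},\Ql)=0$ for $h+s+1<i<2h$, and $H^{2h}_c(Y_{\Fbar},\Ql)=\Ql(-h)$.

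The hypotheses hold by Lemma~\ref{lem:sing}. The group $S_n$ acts on $H^{2h}_c$ by permuting the irreducible components of dimension $h$. There is only one, so the action is trivial. The terms with $i>h+s+1$ therefore sum to $\mean{\phi}q^h$.
\end{proof}

Lemma~\ref{lem:sing} also controls the polynomials with a large square factor.

\begin{lemma}\label{lem:squares}
For $0\leq j\leq n/2$, the number of pairs $(g,f)\in\M_{j,q}\times\M_{n-2j,q}$ with $g^2f\in I$ is at most $3^nq^{\max(h-j,s)}$.
\end{lemma}

\begin{proof}
These pairs are the $\FF_q$-points of a variety $W\subseteq\A^{n-j}$, defined by $m$ equations of degree at most $3$ in the coefficients of $g$ and $f$. By B\'ezout's inequality the degrees of its components sum to at most $3^m$. Hence it has at most $3^mq^{\dim W}$ points over $\FF_q$, see \cite[Lemma~2.1]{CM}.

Let $W'$ be the intersection of $Y$ with the linear space $z_1=z_2$, \dots, $z_{2j-1}=z_{2j}$, which has dimension $n-j$. Then $W'$ maps onto $W$. The Jacobian matrix of the equations of $W'$ inside this linear space is obtained from that of $Y$ by replacing $j$ pairs of equal columns by their sums. As $p\neq2$, it has rank $m$ outside $R$. So $\dim W\leq\dim W'\leq\max(n-j-m,s)$.
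\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:fixed} and \ref{thm:master}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:master}]
For $h=n$ the left hand side is zero, so let $h<n$ and $I=I(f_0,h)$. Put $\eta=k^{-k}$ if $k<n$, and $\eta=0$ if $k\geq n$.

Take $\phi^\pm$ from Proposition~\ref{prop:sieve}. Since $N_I(\sigma)\geq0$, Proposition~\ref{prop:beta} gives
\[
\Sigma_I(\phi^-)\leq\sum_{f\in I}\beta(f)=\Sigma_I(2^{-\omega})\leq\Sigma_I(\phi^+).
\]
Moreover $|\mean{\phi^\pm}-a_n|\leq\mean{\phi^+-\phi^-}\ll\eta a_n$. So Theorem~\ref{thm:cheb} yields
\begin{equation}\label{eq:betasum}
\sum_{f\in I}\beta(f)=a_nq^h(1+O(\eta))+O\big((C_2k)^nq^{(h+s+1)/2}\big)
\end{equation}
with $C_2\geq1$. This estimate is valid for $h=0$ too.

Since $b_q=\beta*\gamma$, we have
\begin{equation}\label{eq:conv}
\sum_{f\in I}b_q(f)=\sum_{d=0}^nM_d,\qquad M_d=\sum_{D\in\M_{d,q}}\gamma(D)\sum_{\substack{f\in\M_{n-d,q}\\ Df\in I}}\beta(f).
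\end{equation}

Suppose first that $d\leq h$. Then $Df\in I$ if and only if $f\in I(f_D,h-d)$, where $f_D\in\M_{n-d,q}$ is the quotient in the division of $f_0$ by $D$. Replacing $(n,h)$ by $(n-d,h-d)$ increases neither $s$ nor $\eta$. Hence \eqref{eq:betasum} and \eqref{eq:Gamma} give
\[
M_d=\Gamma_da_{n-d}q^{h-d}(1+O(\eta))+O\big((C_2k)^nq^{(h+s+1)/2}\big).
\]

Now suppose that $d>h$. Each $D$ with $\gamma(D)\neq0$ is $g^2$ or $Tg^2$, according to the parity of $d$, with $\deg g=\lfloor d/2\rfloor\geq h/2$. As $0\leq\beta,\gamma\leq1$ and $s\leq h$, Lemma~\ref{lem:squares} and \eqref{eq:Gamma} give
\[
0\leq M_d\leq3^nq^{(h+s)/2},\qquad0\leq\Gamma_da_{n-d}q^{h-d}\leq q^{h/2}.
\]

Summing over $d$ and using \eqref{eq:B}, whose terms are nonnegative, we arrive at
\[
\sum_{f\in I}b_q(f)=B_{n,q}q^h(1+O(\eta))+O\big(n(3C_2k)^nq^{(h+s+1)/2}\big).
\]
It remains to divide by $B_{n,q}q^h$ and to note that $B_{n,q}\geq a_n\gg n^{-1/2}$.
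\end{proof}

From now on $C$ is the constant of Theorem~\ref{thm:master}, and we assume that $C\geq2$. Since $p\geq3$, we have $2\theta\geq\lfloor2h/3\rfloor-1$. This implies
\begin{equation}\label{eq:thetabounds}
\theta\geq\frac h3-1,\qquad\theta\geq\max\Big(\frac12,\frac h8\Big)\ \text{ if }h\geq3,\qquad\theta\geq1\ \text{ if }h\geq5.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $h=\lfloor\epsilon n\rfloor+1$, $Q=q^{\epsilon/3}$ and $k=\lfloor Q/(2C)\rfloor$. If $C_0$ is large enough, then $k\geq1$ and $Ck^{-k}\leq\exp(-Q)$. By \eqref{eq:thetabounds} we have $q^{-\theta}\leq qQ^{-n}$, so Theorem~\ref{thm:master} gives
\[
\left|\frac{\mean{b_q(f)}_{f\in I(f_0,h)}}{B_{n,q}}-1\right|\leq q2^{-n}+\exp(-Q)
\]
for every $f_0\in\M_{n,q}$. Finally, $B_{n,q}\sim K_q/\sqrt{\pi n}$ by Lemma~\ref{lem:B}.
\end{proof}

For bounded $q$, the estimate \eqref{eq:mainerror} asserts only an upper bound, which is a routine application of Selberg's sieve.

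\begin{lemma}\label{lem:selberg}
For $1\leq h\leq n$ and $f_0\in\M_{n,q}$ we have $\mean{b_q(f)}_{f\in I(f_0,h)}\ll h^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of inert primes of degree at most $h/8$. If $b_q(f)=1$, then no $P\in\mathcal P$ divides $f$ exactly once. This excludes a proportion $g_P=\|P\|^{-1}-\|P\|^{-2}$ of the classes modulo $P^2$. The interval is exactly equidistributed modulo each polynomial of degree at most $h$. So Selberg's sieve, with weights supported on the subsets $\mathcal A\subseteq\mathcal P$ of total degree at most $h/4$, has no remainder term. It bounds the mean by $1/G$, where
\[
G=\sum_{\mathcal A}\prod_{P\in\mathcal A}\frac{g_P}{1-g_P}.
\]

Form a random subset of $\mathcal P$ by including each $P$ independently with probability $g_P$. The probability that its total degree is at most $h/4$ equals $G\prod_{P\in\mathcal P}(1-g_P)$. The expected total degree is at most $h/8$, so this probability is at least $\frac12$ by Markov's inequality. Thus $1/G\leq2\exp(-\sum_{P\in\mathcal P}g_P)$.

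A prime of degree $j$ with root $\alpha$ is inert exactly when $-\alpha$ is a nonsquare in $\FF_{q^j}$. So there are $q^j/(2j)+O(q^{j/2}/j)$ inert primes of degree $j$, and $\sum_{P\in\mathcal P}g_P=\frac12\log h+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h=\lfloor\epsilon n\rfloor+1\geq3$, and let $\mathcal E$ be the left hand side of the inequality in Theorem~\ref{thm:master}. By Lemma~\ref{lem:B}, it suffices to prove that $\mathcal E\to0$ uniformly as $q^\epsilon\to\infty$, and that
\begin{equation}\label{eq:goal}
\mathcal E\ll_\epsilon q^{-\min(\theta,1)}.
\end{equation}
Indeed, \eqref{eq:thetabounds} gives $\theta\geq\frac12$ in all cases, and $\theta\geq1$ when $\epsilon\geq\frac4n$.

Suppose that $q^{\epsilon/32}\geq2C$, and take $k=\lceil q^{\epsilon/32}\rceil$. Then $k\geq4$ and $Ck\leq q^{\epsilon/16}$, while $\theta\geq\epsilon n/8$ by \eqref{eq:thetabounds}. Therefore
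\[
\mathcal E\leq q^{-\epsilon n/16}+C\exp(-q^{\epsilon/32}).
\]
This proves \eqref{eq:mainasymp}. It also proves \eqref{eq:goal} when $q^{\epsilon/32}\geq2C$ and $n\geq16/\epsilon$.

If $n<16/\epsilon$, then \eqref{eq:goal} follows from Theorem~\ref{thm:master} with $k=n$. If $q^{\epsilon/32}<2C$, then $q\ll_\epsilon1$, and Lemma~\ref{lem:selberg} gives $\mathcal E\ll\sqrt{n/h}\leq\epsilon^{-1/2}$. So \eqref{eq:goal} holds in this case as well.
\end{proof}

\section{Sharpness of the error terms}\label{sec:sharp}

\subsection{The error $q^{-1}$}
For given $h$, the intervals $I(f_0,h)$ partition $\M_{n,q}$. So by Lemma~\ref{lem:B}, for all $q$, $n$ and $\epsilon$ there is an $f_0\in\M_{n,q}$ with
\[
\mean{b_q(f)}_{\|f-f_0\|\leq\|f_0\|^\epsilon}\geq B_{n,q}\geq\frac1{4^n}\binom{2n}{n}\Big(1+\frac1{2q}\Big).
\]
Hence the error term in \eqref{eq:mainerror} has the right order of magnitude in both $q$ and $n$.

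\subsection{The exponent $\theta$}
Fix an even $n\geq2$, and let $p>n$, $h=n-1$ and $I=I(T^n,h)$, so that $\theta=\frac n2-1$. We show that
\begin{equation}\label{eq:sharp}
\left|\mean{b_q(f)}_{f\in I}-B_{n,q}\right|\sim\left|\binom{1/2}{n}\right|q^{-\theta},\qquad q\to\infty.
\end{equation}
Thus the exponent in \eqref{eq:fixedn} cannot be increased in general.

We use the classical point counts for quadrics \cite[Thms.~6.26 and~6.27]{LN}. A nondegenerate quadratic form in $N$ variables over $\FF_q$ takes a value $c$ exactly $q^{N-1}+O(q^{N/2})$ times, and the error is $O(q^{(N-1)/2})$ if $c\neq0$. For $c=0$ and even $N$ the error is $\pm(q-1)q^{N/2-1}$, where the sign is the quadratic character of $(-1)^{N/2}$ times the determinant of the form.

The number $N_I(\sigma)$ counts the zeros of $\sum z_i^2$ on the $\FF_q$-vector space $Z_\sigma$. An $\FF_q$-basis of $Z_\sigma$ is a basis of $\Fbar^n$, and its determinant $\delta$ satisfies $\delta^q=\operatorname{sgn}(\sigma)\delta$. The form has determinant $\delta^2$, which is a square in $\FF_q$ exactly when $\sigma$ is even. By \eqref{eq:exp} we have $\mean{2^{-\omega}\operatorname{sgn}}=\binom{1/2}{n}$. In the notation of \eqref{eq:conv}, this gives
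\[
M_0=a_nq^{n-1}\pm\binom{1/2}{n}(q-1)q^{n/2-1}.
\]

Let $1\leq d\leq n$. At most $q^{d/2}$ polynomials $D\in\M_{d,q}$ lie in the support of $\gamma$, and at most $q^{(d-1)/2}$ of these have a vanishing coefficient of $T^{d-1}$. For $d<n$, the variety attached to $I(f_D,h-d)$ is the quadric $z_1^2+\dots+z_{n-d}^2=c$, where $-c$ is that coefficient. The point counts above therefore give
\[
M_d=\Gamma_da_{n-d}q^{n-1-d}+O(q^{(n-1)/2}).
\]
This also holds for $d=n$, where both $M_n$ and the main term are at most $q^{(n-1)/2}$. Summing over $d$, using \eqref{eq:B} and dividing by $q^{n-1}$, we obtain \eqref{eq:sharp}.

\end{document}
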